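# Absolutely continuous spectrum and the sharp Kato bound for Coulomb-size potentials in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a bounded real function on $\mathbb R^d$, $d\ge2$, with $a=\limsup_{|x|\to\infty}|x||V(x)|<\infty$. We prove that $-\Delta+V$ has purely absolutely continuous spectrum of infinite multiplicity on $(4a^2/\pi^2,\infty)$. No smoothness, symmetry or oscillation of $V$ is assumed. The constant is optimal in every dimension. In particular, the positive spectrum is purely absolutely continuous whenever $V=o(1/|x|)$.

## 1. Introduction

Throughout, $d\ge 2$, $r=|x|$, $V\in L^\infty(\mathbb R^d;\mathbb R)$, and
$$H=-\Delta+V,\qquad a=\limsup_{r\to\infty}r|V(x)|<\infty .$$

### Previous results

*Eigenvalues.* Kato [K] proved in 1959 that $H$ has no eigenvalue above $a^2$, in any dimension. In one dimension, Halvorsen and Atkinson–Everitt [AE] found the optimal bound $4a^2/\pi^2$; see also [L]. The method uses Prüfer variables and is specific to ordinary differential equations. See [S, §12] for the history.

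*Continuous spectrum in one dimension.* Remling [R] proved that the spectrum above $4a^2/\pi^2$ is purely absolutely continuous. Kiselev [Ki] excluded singular continuous spectrum at all energies.

*Continuous spectrum for $d\ge2$.* Pure absolute continuity is known under short-range conditions, such as $V=O(r^{-1-\epsilon})$ [A] or $\sum_j2^j\sup_{r\sim 2^j}|V|<\infty$ [H, Ch. XIV]. Results for a given potential with slower decay assume derivative bounds, oscillation or other structure; see [D, DK, JM].

Under the size condition $\int_1^\infty \rho\,\sup_{r=\rho}|V|^2\,d\rho<\infty$, Denisov showed that the absolutely continuous spectrum fills $[0,\infty)$ for almost every coupling constant (see [D, §6]). That condition does not cover all $V=o(1/r)$, and the conclusion does not exclude singular spectrum. Standard Mourre theory does not apply either, because only one commutator is available; see [GM].

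Recently Becker and Yang [BY] disproved Simon's $L^2$ conjecture. They constructed potentials with $\int r^{1-d}V^2<\infty$ and pure point spectrum. So one-dimensional results on slowly decaying potentials can fail for $d\ge2$.

### New results

**Theorem 1.** *The spectrum of $H$ in $(4a^2/\pi^2,\infty)$ is purely absolutely continuous, and it has infinite multiplicity at almost every energy. Equivalently, the parts of $H$ and $-\Delta$ in this interval are unitarily equivalent.*

**Theorem 2.** *Let $k>2a/\pi$, and let $u\in H^2_{\rm loc}(\mathbb R^d)$ solve $(-\Delta+V-k^2)u=0$. If $(1+r)^su\in L^2$ for some $s>-\frac12+\frac a{\pi k}$, then $u=0$.*

To my knowledge, for $d\ge2$ neither the presence of absolutely continuous spectrum nor the absence of singular continuous spectrum was known for general $V=o(1/r)$, and Kato's $a^2$ was the best general eigenvalue bound. Nothing is claimed here about the continuous spectrum below $4a^2/\pi^2$.

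*Both constants are optimal.* Given $a,k>0$, the construction in [L, proof of Theorem 1.2] gives a half-line potential $q$ with $\limsup r|q(r)|=a$. It also gives a real solution $w\ne0$ of $-w''+qw=k^2w$ with $|w(r)|\le r^{-a/(\pi k)+o(1)}$.

Choose $r_0>0$ with $w(r_0)\neq0$, and put $u=r^{(1-d)/2}w$ for $r\ge r_0$. Extend $u$ to a $C^{1,1}$ function with no zeros in $\{r\le r_0\}$. Set $V=k^2+\Delta u/u$ in that ball and $V=q-(d-1)(d-3)/(4r^2)$ outside it. Then $u$ solves the equation, and $(1+r)^su\in L^2$ for all $s<-\frac12+\frac a{\pi k}$. In particular, every energy in $(0,4a^2/\pi^2)$ can be an eigenvalue.

### Method

The starting point is the commutator method of Arita and Ito [AI], which follows Ito and Skibsted [IS]. One commutes with a weighted generator of radial translations. The first-order terms that result have no sign, and they are controlled by using the equation and the Cauchy–Schwarz inequality with carefully matched weights.

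Here the term without a sign is $rV\operatorname{Re}(\bar u\,\partial_ru)$, and it is as large as the positive terms. We use three further ingredients.

1. A sharp $L^1$ Bernstein inequality for nonnegative functions produces the factor $2/\pi$ (§2).
2. For the wave equation, a radial weight depending on $r/t$ and singular on the light cone shows that waves concentrate near the cone at a power rate (§4). This draws on Morawetz's multipliers [M], Graf's convex functions of $x/t$ [G], and Alinhac's ghost weight [Al].
3. Any power rate of concentration implies absolute continuity (§5).

**Conventions.** Rescaling $x$ changes the pair $(k^2,a)$ into $(1,a/k)$. We therefore work near energy $1$ and assume from now on that
$$a<\pi/2 .$$
We write $\|\cdot\|$ for the $L^2$ norm and $u_r=\frac xr\cdot\nabla u$. Inner products are linear in the second entry. We fix an even $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$.

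## 2. A sharp Bernstein inequality

**Lemma 3.** *Every nonnegative trigonometric polynomial $F$ of degree at most $n$ satisfies*
$$\int_0^{2\pi}|F'|\le\frac{2n}\pi\int_0^{2\pi}F .$$

*Proof.* Let $n\ge1$, and let $\mathcal C$ be the compact convex set of such polynomials with $\int F=1$. The convex functional $\int|F'|$ attains its maximum $\Lambda>0$ at an extreme point $F$ of $\mathcal C$.

List the zeros of $F$ on the circle as $z_1,\dots,z_m$, each repeated half its multiplicity, and put $\Pi=\prod_j\sin^2\frac{x-z_j}2$. Then $F/\Pi$ is a strictly positive trigonometric polynomial of degree at most $n-m$. If $m<n$, choose a real $q\neq0$ of degree at most $1$ with $\int q\Pi=0$. Then $F\pm sq\Pi\in\mathcal C$ for small $s$, contradicting extremality. Hence
$$F=P^2,\qquad P=\text{const}\cdot\prod_{j=1}^n\sin\frac{x-z_j}2 .$$

We have $(\log F)''<0$ away from the set $Z$ of zeros. So the set $Z'$ of local maxima alternates with $Z$ on the circle. For real smooth periodic $W$, put
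$$L(W)=2\sum_{x\in Z'}W(x)-2\sum_{x\in Z}W(x).$$
Then $L(W)\le\int|W'|$, with equality for $W=F$. Thus $\Lambda\int W-L(W)$ is nonnegative on nonnegative polynomials of degree at most $n$, and it vanishes at $F$.

Translate so that $F$ has a global maximum at $0$. Then $P'(0)=0$. Consequently $P_1=P'\cot(x/2)$, like $P$, is $e^{-inx/2}$ times a polynomial of degree at most $n$ in $e^{ix}$. We may therefore take $W=(P+sP_1)^2$ and differentiate at $s=0$. The function $2PP_1=F'\cot(x/2)$ vanishes on $Z\cup Z'$ except at $0$, where it equals $2F''(0)$. Hence
$$\Lambda\int_0^{2\pi}F'\cot\frac x2\,dx=4F''(0)<0 .$$
Write the even part of $F$ as $\sum_{l=0}^nc_l\cos lx$. The odd part does not contribute, and $\int_0^{2\pi}\sin lx\cot\frac x2\,dx=2\pi$ for $l\ge1$. So
$$\Lambda\sum lc_l=\frac2\pi\sum l^2c_l>0. \tag{1}$$

Parseval's identity for the indicator of $l$ consecutive points of $\mathbb Z/n\mathbb Z$ gives
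$$l(n-l)=\sum_{j=1}^{n-1}\frac{1-\cos(2\pi jl/n)}{2\sin^2(\pi j/n)},\qquad 0\le l\le n .$$
Since $0$ is a global maximum,
$$\sum_l l(n-l)c_l=\sum_{j=1}^{n-1}\frac{2F(0)-F(2\pi j/n)-F(-2\pi j/n)}{4\sin^2(\pi j/n)}\ge0 .$$
Together with (1), this gives $\Lambda\le2n/\pi$. ∎

We shall use the following consequence of Plancherel's theorem:
$$\|\nabla\phi\|\le\|\phi\|+\|(\Delta+1)\phi\|. \tag{2}$$

**Lemma 4.** *For every $\eta>0$ there are $\rho$ and $C$ such that, for all $\phi\in H^2(\mathbb R^d)$,*
$$\int_{r>\rho}|\operatorname{Re}(\bar\phi\phi_r)|\le\Big(\frac2\pi+\eta\Big)\|\phi\|^2+C\|(\Delta+1)\phi\|^2 .$$

*Proof.* First let $\phi$ be a Schwartz function on $\mathbb R$ with Fourier support in $[-\sigma,\sigma]$. Then $|\sum_j\phi(x+jL)|^2$ is an $L$-periodic trigonometric polynomial with frequencies in $[-2\sigma,2\sigma]$. Applying Lemma 3 and letting $L\to\infty$ gives
$$\int|\operatorname{Re}(\bar\phi\phi')|\le\frac{2\sigma}\pi\|\phi\|^2.$$
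By Fubini and density, the same bound holds in $\mathbb R^d$ for the derivative in any fixed unit direction $\mathbf n$, if $\phi\in L^2$ has Fourier support in $\{|\xi|\le\sigma\}$.

Split a general $\phi\in H^2$ at frequency $|\xi|=\sigma>1$. The high-frequency part has $H^1$ norm at most $C_\sigma\|(\Delta+1)\phi\|$. Take $\sigma$ close to $1$ and apply Young's inequality to the cross terms. This gives
$$\int|\operatorname{Re}(\bar\phi\,\partial_{\mathbf n}\phi)|\le\Big(\frac2\pi+\frac\eta2\Big)\|\phi\|^2+C_\eta\|(\Delta+1)\phi\|^2. \tag{3}$$

Take a real $j\in C_c^\infty(\{r<1\})$ with $\|j\|=1$. For $1<L<\rho$, put $j_y(x)=L^{-d/2}j((x-y)/L)$, $\phi_y=j_y\phi$ and $\mathbf n=y/|y|$. For $r>\rho$,
$$j_y^2|\operatorname{Re}(\bar\phi\phi_r)|\le|\operatorname{Re}(\bar\phi_y\partial_{\mathbf n}\phi_y)|+|j_y\nabla j_y||\phi|^2+\frac{2L}\rho j_y^2|\phi||\nabla\phi| .$$
Integrate in $x$ and $y$, and apply (3) to each $\phi_y$. The integral in the lemma is then at most
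$$\Big(\frac2\pi+\frac\eta2\Big)\|\phi\|^2+2C_\eta\|(\Delta+1)\phi\|^2+C\Big(\frac{C_\eta}{L^2}+\frac1L+\frac L\rho\Big)\|\phi\|_{H^1}^2 .$$
Choose $L$ large, then $\rho$ large, and use (2). ∎

## 3. Proof of Theorem 2

Here $k=1$. Decreasing the exponent if necessary, we may assume that $(1+r)^{s_0}u\in L^2$, where $s_0\le0$ and $1+2s_0>2a/\pi$. Fix $b>a$ and $\eta>0$ with $b(2/\pi+\eta)<1+2s_0$. In particular $b<2$.

**Step 1: a weighted estimate.** We claim that there are $\rho\ge1$ and $C$ such that
$$\|r^sw\|\le C\|r^{s+1}(H-1)w\| \tag{4}$$
for all $s\ge s_0$ and all $w\in H^2$ with compact support in $\{r>\rho\}$.

Take $\rho$ so large that $r|V|\le b$ for $r>\rho$ and Lemma 4 applies. Put
$$\phi=r^sw,\qquad Z=\phi_r+\frac{d-2}{2r}\phi,\qquad g=r^{s+1}(H-1)w.$$
Then
$$(\Delta+1)\phi-\frac{2s}rZ+\frac{s^2}{r^2}\phi=V\phi-\frac gr . \tag{5}$$
Integration by parts gives
$$\operatorname{Re}\langle rZ,\Delta\phi\rangle=0,\qquad \operatorname{Re}\langle rZ,r^{-2}\phi\rangle=0,\qquad\operatorname{Re}\langle rZ,\phi\rangle=-\|\phi\|^2 .$$
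Pairing (5) with $rZ$, as in [H, §14.7], we obtain
$$\|\phi\|^2+2s\|Z\|^2\le b\int|\operatorname{Re}(\bar\phi Z)|+\|g\|\|Z\|. \tag{6}$$

If $s\ge2$, the right side is at most $\frac12\|\phi\|^2+\frac52\|Z\|^2+\frac12\|g\|^2$. Hence $\|\phi\|\le\|g\|$.

If $s_0\le s\le2$, put $N=\|\phi\|+\|g\|$. For large $\rho$, (5) and (2) give
$$\|(\Delta+1)\phi\|\le CN/\rho,\qquad \|Z\|\le\|\phi\|+CN/\rho.$$
Now (6) and Lemma 4 yield
$$\big(1+2s_0-b(2/\pi+\eta)\big)\|\phi\|^2\le\|g\|\|\phi\|+CN^2/\rho ,$$
with $C$ independent of $\rho$. Increasing $\rho$ proves (4).

**Step 2: faster decay.** The equation implies
$$\int_{R<r<2R}|\nabla u|^2\le C\int_{R/2<r<4R}|u|^2,\qquad R\ge1. \tag{7}$$
Suppose $(1+r)^su\in L^2$ for some $s\ge s_0$. Apply (4) to $w=(\chi(r/R')-\chi(r/R))u$ with $R>\rho$, and let $R'\to\infty$. The contribution of the outer annulus tends to zero by (7). Thus
$$\int_{r>2R}r^{2s}|u|^2\le C\int_{R<r<2R}r^{2s}(|u|^2+|\nabla u|^2), \tag{8}$$
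with $C$ independent of $s$ and $R$.

Put $I(R)=\int_{r>R}r^{2s}|u|^2$. By (7) and (8),
$$I(4R)\le C_s\big(I(R/2)-I(4R)\big),$$
where $C_s$ is locally bounded in $s$. So $I(4R)\le\frac{C_s}{1+C_s}I(R/2)$. Iterating gives $I(R)=O(R^{-\nu})$, with $\nu>0$ locally uniform in $s$. We may therefore replace $s$ by $s+\nu/4$. Repeating this shows that $(1+r)^su\in L^2$ for every $s$.

**Step 3: vanishing.** Fix $R$ in (8), divide by $(2R)^{2s}$, and let $s\to\infty$. This gives $u=0$ for $r>2R$. A solution of $|\Delta u|\le C|u|$ on $\mathbb R^d$ that vanishes on an open set vanishes identically [H, §17.2]. Hence $u=0$. ∎

**Corollary 5.** *For every $\eta>0$ there is $C_\eta$ such that, for all $\phi\in H^2$,*
$$\int|V||\phi|^2\le\eta\|\phi\|^2+C_\eta\|(H-1)\phi\|^2,$$
$$\int r|V||\operatorname{Re}(\bar\phi\phi_r)|\le\Big(\frac{2a}\pi+\eta\Big)\|\phi\|^2+C_\eta\|(H-1)\phi\|^2 .$$

*Proof.* By Theorem 2, $\mathbf 1_{[1-\nu,1+\nu]}(H)\to0$ strongly as $\nu\to0$. If $W$ is bounded and tends to zero at infinity, then $W\mathbf 1_{[0,2]}(H)$ is compact. So $\|W\mathbf 1_{[1-\nu,1+\nu]}(H)\|\to0$, and for every $\eta'>0$,
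$$\|W\phi\|\le\eta'\|\phi\|+C_{W,\eta'}\|(H-1)\phi\|. \tag{9}$$
Taking $W=|V|^{1/2}$ gives the first inequality.

For the second, use Lemma 4 on $\{r>\rho\}$ with $\rho$ large, together with $\|(\Delta+1)\phi\|\le\|(H-1)\phi\|+\|V\phi\|$. The integral over $\{r\le\rho\}$ is at most $C\|\mathbf 1_{r\le\rho}\phi\|\|\nabla\phi\|$. Now use (2), and use (9) with $W=V$ and $W=\mathbf 1_{r\le\rho}$. ∎

## 4. Concentration near the light cone

Let $K=\sqrt{\max(H,0)}$. For $0<\epsilon<1/4$ and $R\ge1$, put
$$\mathcal H_\epsilon=\operatorname{Ran}\mathbf 1_{(1-\epsilon,1+\epsilon)}(K),\qquad\mathcal S_R=\{\psi\in\mathcal H_\epsilon:\ \|\psi\|\le1,\ \|r\psi\|\le R\}.$$

**Proposition 6.** *There are $\epsilon,\delta,C>0$ such that, for all $R\ge1$, $\psi\in\mathcal S_R$ and $T>0$,*
$$\big\|\min\{1,|r/T-1|\}\,e^{-iTK}\psi\big\|\le C(R/T)^\delta .$$

The proof occupies the rest of this section.

### 4.1. Slowly varying weights

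For $g\in C_c^\infty(\mathbb R)$ and real bounded Lipschitz $\omega$, we have the standard bound
$$\|[g(H),\omega]\|\le C_g\|\nabla\omega\|_\infty. \tag{10}$$
To see this, let $B=(H+\|V\|_\infty+1)^{-1}$. As a form on $H^1$, $[H,\omega]=-\nabla\cdot(\nabla\omega)-(\nabla\omega)\cdot\nabla$. Hence $\|[B,\omega]\|\le C\|\nabla\omega\|_\infty$. Write $g(H)=\tilde g(B)$ with $\tilde g\in C_c^\infty$. Then (10) follows from Fourier inversion and $\|[e^{isB},\omega]\|\le|s|\|[B,\omega]\|$.

Taking $\omega=\min(r,n)$ and letting $n\to\infty$ gives
$$\|rg(H)\phi\|\le\|g\|_\infty\|r\phi\|+C_g\|\phi\|. \tag{11}$$

For $u\in\mathcal H_\epsilon$ with $\|u\|\le1$, we also have
$$\|\omega(K-1)u\|\le2\epsilon\|\omega u\|+C_\epsilon\|\nabla\omega\|_\infty, \tag{12}$$
$$\|(H-1)\omega u\|\le3\epsilon\|\omega u\|+C_\epsilon(\|\nabla\omega\|_\infty+\|\Delta\omega\|_\infty), \tag{13}$$
$$\Big|\int\omega\big(|Ku|^2-|\nabla u|^2-V|u|^2\big)\Big|\le C_\epsilon\|\nabla\omega\|_\infty. \tag{14}$$
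In (13) we assume in addition that $\omega$ is smooth with bounded Laplacian.

Indeed, on $\mathcal H_\epsilon$ the operators $K-1$ and $H-1$ agree with operators $g(H)$, where $g\in C_c^\infty$ satisfies $|g|\le2\epsilon$ and $|g|\le3\epsilon$ respectively. So (10) gives (12) and (13). For (14), both $\int\omega|Ku|^2$ and $\int\omega(|\nabla u|^2+V|u|^2)$ equal $\langle\omega u,Hu\rangle+O(\|\nabla\omega\|_\infty)$. The first equality uses (10), and the second uses integration by parts.

### 4.2. The multiplier

Fix $\kappa\in(0,1/4)$ with $2a/\pi<1-7\kappa^2$. For $0\le v<1$, define
$$h=(v^2+\kappa^2)(1-v^2)^{-7/8},\qquad G=vh,\qquad f=vG+\int_v^1G(s)\,ds .$$
The multiplier will be $f(r/t)\partial_t+G(r/t)\partial_r$. Put
$$m=\frac{vh'}h=\frac{2v^2}{v^2+\kappa^2}+\frac{7v^2}{4(1-v^2)},\qquad\beta=v+\frac vm,\qquad c=1-v^2-\frac{v^2}m .$$
Then $f'=vG'$ and $G'=(1+m)h\ge\kappa^2$. Moreover,
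$$\frac{v^2}m\le\min\Big\{\frac47(1-v^2),\frac{v^2+\kappa^2}2\Big\},\qquad mc=\frac{2v^2(1-v^2)}{v^2+\kappa^2}+\frac34v^2 .$$
It follows that
$$c\ge\tfrac37(1-v^2),\qquad mc\ge\tfrac34v^2, \tag{15}$$
$$c\ge1-7\kappa^2\ \text{ for }v\le2\kappa,\qquad mc\ge\tfrac34\ \text{ for }v\ge\kappa. \tag{16}$$

For complex numbers $u_t,u_r$ and $0<v<1$, completing the square gives
$$Q:=G'|u_r+vu_t|^2+h(|u_t|^2-|u_r|^2)=h\big(m|u_r+\beta u_t|^2+c|u_t|^2\big). \tag{17}$$

We need two more pointwise bounds:
$$f-G=\int_v^1(1-s)G'(s)\,ds\ge\frac{\kappa^2}2(1-v)^2, \tag{18}$$
$$f|u_t|^2+G\operatorname{Re}(\bar u_tu_r)\le C_\kappa Q. \tag{19}$$
The identity in (18) is an integration by parts. To prove (19), write its left side as
$$(f-G\beta)|u_t|^2+G\operatorname{Re}\big(\bar u_t(u_r+\beta u_t)\big).$$
By (15), we have $f-G\beta\le\int_v^1G\le8(1-v^2)^{1/8}\le C_\kappa hc$ and $G\le\frac2{\sqrt3}h\sqrt{mc}$. Now use (17).

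Finally, choose smooth real functions $\chi_1,\chi_2$ of $v$ with $\chi_1^2+\chi_2^2=1$, $\chi_2=0$ for $v\le\kappa$, and $\chi_1=0$ for $v\ge2\kappa$. Put
$$\tilde f=f-\chi_2^2G\beta .$$

### 4.3. The wave and its exterior part

Let $\lambda\ge2$ and $\tau\ge R$, with $\tau$ so large that $r|V|\le\pi/2$ for $r\ge\kappa\tau$. For $\psi\in\mathcal S_R$, set
$$u(t)=e^{-i(t-\tau)K}\psi,\qquad \tau\le t\le\lambda\tau,\qquad v=r/t .$$
Then $u$ is smooth in $t$ with values in $H^2$. It satisfies $u_t=-iKu$ and $u_{tt}-\Delta u+Vu=0$.

We write $O_*$ for any quantity bounded in absolute value by
$$C\lambda^MR/\tau,$$
where $C$ and $M$ are independent of $\psi,R,\tau,\lambda,t$. They may depend on $V$ and on the parameters $\kappa,\eta,\epsilon$, which are chosen in that order.

Put
$$\mathsf e=\tfrac12(|u_t|^2+|\nabla u|^2),\qquad \ell=\tfrac12(|u_t|^2-|\nabla u|^2),\qquad p=\operatorname{Re}(\bar u_t\nabla u),$$
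and let $p_r=\operatorname{Re}(\bar u_tu_r)$ be the radial component of $p$. Note that $|p_r|\le\mathsf e$. The equation gives
$$\begin{aligned}\partial_t\mathsf e&=\operatorname{div}p-V\operatorname{Re}(\bar uu_t),\\ \partial_tp_j&=\sum_i\partial_i\operatorname{Re}(\partial_i\bar u\,\partial_ju)+\partial_j\ell-V\operatorname{Re}(\bar u\,\partial_ju).\end{aligned} \tag{20}$$

We first show that
$$\int_{r\ge t-\tau/2}(\mathsf e+|u|^2)=O_*. \tag{21}$$
Let $\theta=\theta_0((r-t)/\tau)$, where $\theta_0$ is smooth and nondecreasing, vanishes on $(-\infty,-3/4]$, and equals $1$ on $[-1/2,\infty)$. On the support of $\theta$ we have $r\ge\tau/4$, so $|V|\le C/\tau$. By (20),
$$\frac d{dt}\int\theta^2\big(\mathsf e+\tfrac12V|u|^2\big)=-\int\partial_r(\theta^2)\big(\mathsf e+p_r+\tfrac12V|u|^2\big)\le C\tau^{-2}.$$
At $t=\tau$ we have $\|\theta u\|\le4R/\tau$. So (12) and (14) give $\int\theta^2\mathsf e=O_*$ at that time. Integrating in $t$ gives the same bound up to $t=\lambda\tau$. Then (12) gives $\|\theta u\|^2=O_*$, proving (21).

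Let $\zeta=1-\chi(4\lambda(1-v))$ for $v<1$, and $\zeta=0$ for $v\ge1$. Then $1-v\ge1/(4\lambda)$ on the support of $\zeta$. Also $\zeta=1$ for $r\le t-\tau/2$, and in particular on the support of $\chi_1$.

The weights $\omega$ used below are $\zeta$ or $\zeta^2$ times fixed functions of $x/t$. These functions, and the derivatives of them that we need, grow at most like a power of $(1-v)^{-1}$. Thus $\|\omega\|_\infty\le C\lambda^M$, and the derivative terms in (12)–(14) are $O_*$. In particular,
$$\|\omega u\|^2\le(1-2\epsilon)^{-2}\|\omega u_t\|^2+O_*,\qquad\int\omega\ell=\frac12\int\omega V|u|^2+O_*. \tag{22}$$

### 4.4. The commutator identity

Define
$$\Phi(t)=\int\zeta^2\big(f\mathsf e+Gp_r+\tfrac12\tilde fV|u|^2\big)\,dx .$$
Differentiate, use (20), and integrate by parts in $x$. No derivative falls on $V$. In $t\Phi'$, all terms containing a derivative of $\zeta$ are $O_*$ by (21). Using $\partial_tv=-v/t$, $f'=vG'$ and $tG=rh$, we find
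$$\begin{aligned}-t\Phi'=\int\zeta^2\Big[&v^2G'\mathsf e+2vG'p_r+G'|u_r|^2+h(|\nabla u|^2-|u_r|^2)+(G'+(d-1)h)\ell\\&+h\,rV\operatorname{Re}\big(\bar u(u_r+\chi_2^2\beta u_t)\big)+\tfrac12v\tilde f'V|u|^2\Big]+O_* .\end{aligned}$$

Substitute $\mathsf e=|u_t|^2-\ell$ and $|\nabla u|^2=|u_t|^2-2\ell$. The first line in the bracket becomes $Q+w_0\ell$, where $w_0=(1-v^2)G'+(d-3)h$. Put $w=\frac12(w_0+v\tilde f')$. By (22),
$$-t\Phi'=\int\zeta^2Q+I_0+I_1+I_2+O_*, \tag{23}$$
where
$$I_0=\int\zeta^2wV|u|^2,\qquad I_1=\int\chi_1^2h\,rV\operatorname{Re}(\bar uu_r),$$
$$I_2=\int\zeta^2\chi_2^2h\,rV\operatorname{Re}\big(\bar u(u_r+\beta u_t)\big).$$

### 4.5. Absorbing the potential

Put $\phi=\chi_1h^{1/2}u$. By (13), $\|(H-1)\phi\|^2\le9\epsilon^2\|\phi\|^2+O_*$. Given $\eta>0$, we require $9\epsilon^2C_\eta\le\eta$, where $C_\eta$ is the constant of Corollary 5.

*The term $I_0$.* On the support of $\chi_2$ we have $|V|\le C/(\kappa\tau)$. On the support of $\chi_1$ we have $|w|+|\tilde f|\le C_\kappa h$. So Corollary 5 gives
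$$\int\zeta^2(|w|+|\tilde f|)|V||u|^2\le C_\kappa\eta\|\phi\|^2+O_*, \tag{24}$$
with $C_\kappa$ independent of $\eta$ and $\epsilon$.

*The term $I_1$.* We have $\chi_1^2h\operatorname{Re}(\bar uu_r)=\operatorname{Re}(\bar\phi\phi_r)+O(t^{-1})|u|^2$. Corollary 5 therefore gives
$$|I_1|\le(2a/\pi+2\eta)\|\phi\|^2+O_* .$$
Furthermore, by (22), (16) and (17),
$$\|\phi\|^2\le\frac1{(1-2\epsilon)^2(1-7\kappa^2)}\int\chi_1^2Q+O_* .$$

*The term $I_2$.* On the support of $\chi_2$ we have $r|V|\le\pi/2$ and $2\sqrt{mc}\ge\sqrt3$. Hence
$$\begin{aligned}|I_2|&\le\frac\pi{2\sqrt3}\int\zeta^2\chi_2^2h\big(c|u|^2+m|u_r+\beta u_t|^2\big)\\&\le\frac{\pi}{2\sqrt3\,(1-2\epsilon)^2}\int\zeta^2\chi_2^2Q+O_* .\end{aligned}$$
The last step uses (22) with $\omega=\zeta\chi_2\sqrt{hc}$.

Both $\frac{2a}{\pi(1-7\kappa^2)}$ and $\frac\pi{2\sqrt3}$ are less than $1$. Taking $\eta$ small and then $\epsilon$ small, we conclude from (23) that
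$$-t\Phi'\ge\sigma\int\zeta^2Q+O_*\qquad\text{for some }\sigma>0. \tag{25}$$

### 4.6. End of the proof

Substitute $\mathsf e=|u_t|^2-\ell$ in $\Phi$ and use (22). The potential terms combine to $\frac12\int\zeta^2(\tilde f-f)V|u|^2$. This is $O_*$, because $\tilde f=f$ for $v\le\kappa$. So (19) gives
$$\Phi\le C_\kappa\int\zeta^2Q+O_* .$$
With (25), this yields $t\Phi'+\alpha\Phi\le O_*$ for some $\alpha\in(0,1)$.

At $t=\tau$, the weights are uniformly bounded for $v\le1/2$, and (21) covers $v\ge1/2$. Thus $\Phi(\tau)\le C+O_*$. Integrating the differential inequality gives
$$\Phi(\lambda\tau)\le C\lambda^{-\alpha}+O_*. \tag{26}$$

In the other direction, (18), (22) and (24) give
$$\Phi\ge\frac{\kappa^2}{16}\|\zeta(1-v)u\|^2-C_\kappa\eta\|\phi\|^2+O_* .$$
Since $\|\phi\|\le C_\kappa\|\zeta(1-v)u\|$, the negative term is absorbed if $\eta$ was chosen small enough. This fixes $\eta$ and $\epsilon$. Combining with (26) and (21), we obtain
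$$\big\|\min\{1,|r/(\lambda\tau)-1|\}\,u(\lambda\tau)\big\|^2\le C\lambda^{-\alpha}+C\lambda^MR/\tau. \tag{27}$$

Proposition 6 is trivial when $T/R$ is bounded. For large $T/R$, choose
$$\lambda=(T/R)^{1/(M+2)},\qquad\tau=T/(\lambda-1).$$
Then $\tau\ge R\lambda^{M+1}$, so the requirements of §4.3 hold and the right side of (27) is $O(\lambda^{-\alpha})$. Also $u(\lambda\tau)=e^{-iTK}\psi$, and
$$|r/T-1|\le2|r/(\lambda\tau)-1|+2/\lambda .$$
This proves Proposition 6 with $\delta=\alpha/(2M+4)$. ∎

## 5. Proof of Theorem 1

Fix $\epsilon$ as in Proposition 6, and put $J=(1-\epsilon,1+\epsilon)$. By rescaling and a countable covering, it suffices to prove that $K$ is purely absolutely continuous on $J$, with infinite multiplicity almost everywhere.

### 5.1. Absolute continuity

For $g\in L^1(\mathbb R)$, write $\hat g(s)=\int e^{-isk}g(k)\,dk$ and $\|\hat g\|_{\mathbb A}=\|g\|_{L^1}$. This norm is submultiplicative and invariant under dilations. If $P_1,P_2$ are square-integrable Hilbert-space-valued functions, then Plancherel's theorem and Cauchy–Schwarz give
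$$\Big\|s\mapsto\int\langle P_1(t),P_2(t+s)\rangle\,dt\Big\|_{\mathbb A}\le\|P_1\|_{L^2}\|P_2\|_{L^2}. \tag{28}$$

Let $\varphi,\psi\in\mathcal S_R$, and write $\varphi(t)=e^{-itK}\varphi$ and $\psi(t)=e^{-itK}\psi$. Let $\mu$ be their complex spectral measure for $K$. Then $\hat\mu(s)=\langle\varphi(t),\psi(t+s)\rangle$ for every $t$.

Fix $T>0$, and let $X$ be multiplication by $\min(r,6T)$. Proposition 6 gives
$$\|(X-t)\varphi(t)\|+\|(X-t)\psi(t)\|\le CT(R/T)^\delta,\qquad T\le t\le6T .$$
Since $X$ is self-adjoint,
$$s\hat\mu(s)=\langle(X-t)\varphi(t),\psi(t+s)\rangle-\langle\varphi(t),(X-t-s)\psi(t+s)\rangle .$$

Average this identity over $t\in[3T,4T]$. If $|s|\le2T$, then $t+s\in[T,6T]$, so the second factors may be cut off to that interval. By (28), $s\hat\mu(s)$ agrees on $[-2T,2T]$ with a function of $\mathbb A$-norm at most $CT(R/T)^\delta$.

Put $\varrho(s)=\chi(s)-\chi(2s)$. The function $\varrho(s/T)/s$ is supported in $[-2T,2T]$ and has $\mathbb A$-norm $C/T$. Therefore
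$$\|\varrho(\cdot/T)\hat\mu\|_{\mathbb A}\le C(R/T)^\delta .$$
Replace $T$ by $2^jT$ and sum over $j\ge1$. This gives
$$\|(1-\chi(\cdot/T))\hat\mu\|_{\mathbb A}\le C(R/T)^\delta.$$

Let $\Gamma_T$ be the Schwartz function with $\hat\Gamma_T=\chi(\cdot/T)$. We have shown that $\mu-\mu*\Gamma_T$ is an $L^1$ function, with
$$\|\mu-\mu*\Gamma_T\|_{L^1}\le C(R/T)^\delta. \tag{29}$$
Since $\mu*\Gamma_T\in L^1$, the measure $\mu$ is absolutely continuous.

Consider the vectors $g(H)\phi$, where $\phi\in C_c^\infty(\mathbb R^d)$ and $g\in C_c^\infty(((1-\epsilon)^2,(1+\epsilon)^2))$. They span a dense subspace of $\mathcal H_\epsilon$. By (11), each is a multiple of an element of $\mathcal S_1$. Hence $K$ is purely absolutely continuous on $J$.

### 5.2. Infinite multiplicity

Represent $K$ on $\mathcal H_\epsilon$ as multiplication by $k$ on $\int_J^\oplus\mathfrak h(k)\,dk$, allowing $\mathfrak h(k)=\{0\}$. Suppose that, for some integer $N\ge1$, the set
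$$S=\{k\in J:\dim\mathfrak h(k)<N\}$$
has positive measure. Let $k_0\in S$ be a density point.

Choose distinct unit vectors $\mathbf n_1,\mathbf n_2,\dots$, which is possible because $d\ge2$. Choose $\phi\in C_c^\infty(\{1/4<r<1/2\})$ with $\|\phi\|=1$. Choose $g$ as in §5.1, with $0\le g\le1$ and $g=1$ near $k_0^2$. Set
$$q_j^R=R^{-d/2}e^{ik_0\mathbf n_j\cdot x}\phi(x/R),\qquad\psi_j^R=g(H)q_j^R .$$

Since $|V|\le C/R$ on the support of $q_j^R$, we have $\|(H-k_0^2)q_j^R\|\le C/R$, uniformly in $j$. Thus
$$\|\psi_j^R-q_j^R\|+\|(K-k_0)\psi_j^R\|\le C/R .$$
By (11), $\psi_j^R\in\mathcal S_R$ for large $R$. By the Riemann–Lebesgue lemma, $\langle\psi_i^R,\psi_j^R\rangle\to\delta_{ij}$ as $R\to\infty$.

Define the rescaled spectral densities
$$D^R_{ij}(z)=R^{-1}\big\langle\psi_i^R(k),\psi_j^R(k)\big\rangle_{\mathfrak h(k)},\qquad k=k_0+z/R,$$
extended by zero for $k\notin J$. By the bounds above and (29), they all belong to
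$$\mathcal K=\Big\{D\in L^1:\ \int(1+z^2)|D|\le C,\quad\|D-D*\Gamma_T\|_{L^1}\le CT^{-\delta}\ \text{ for all }T>0\Big\}.$$
This set is compact in $L^1(\mathbb R)$ by the Kolmogorov–Riesz theorem. Along a diagonal sequence $R\to\infty$, we therefore have $D^R_{ij}\to D_{ij}\in\mathcal K$ for all $i,j$. The limits have three properties.

1. We have $\int D_{jj}=1$ and $D_{ji}=\overline{D_{ij}}$.

2. Every $N\times N$ minor of $(D_{ij}(z))$ vanishes almost everywhere. Indeed, the corresponding minor of $(D^R_{ij}(z))$ vanishes when $k_0+z/R\in S$, and $k_0$ is a density point of $S$.

3. For fixed $i$, $D_{ij}\to0$ in $L^1$ as $j\to\infty$. Indeed, $\hat D^R_{ij}(s)=\langle e^{isR(K-k_0)}\psi_i^R,\psi_j^R\rangle$. Asymptotic orthonormality and Bessel's inequality give $\sum_j|\hat D_{ij}(s)|^2\le1$. So $\hat D_{ij}\to0$ pointwise, and compactness of $\mathcal K$ gives the claim.

Pass to a subsequence of indices along which $D_{jj}\to D_*$ in $L^1$. Then $\int D_*=1$. Choose $j_1<\dots<j_N$ successively large in this subsequence. By properties 1 and 3, the matrix $(D_{j_lj_m})_{l,m\le N}$ can be made arbitrarily close in $L^1$ to $D_*$ times the identity matrix.

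Property 2 then forces $D_*^N=0$ almost everywhere. This contradicts $\int D_*=1$. Hence $\dim\mathfrak h(k)=\infty$ for almost every $k\in J$, and Theorem 1 is proved. ∎
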